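\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{fullpage}

\newtheorem{thm}{Theorem}
\newtheorem{lm}{Lemma}
\theoremstyle{remark}
\newtheorem{ex}{Example}

\newcommand{\gt}{\mathfrak}
\newcommand{\g}{\mathfrak g}
\newcommand{\X}{\mathfrak X}
\newcommand{\Y}{\mathfrak Y}
\newcommand{\D}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\bbk}{\Bbbk}
\newcommand{\dd}{\mathrm d}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ext}{{\textstyle\bigwedge}}

\begin{document}
\title[Normality of commuting schemes]{Normality of commuting schemes\\ of symmetric pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

We work over an algebraically closed field $\bbk$ of characteristic zero.
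Let $\g=\g_0\oplus\g_1$ be the decomposition of a reductive Lie algebra
defined by an involution $\sigma$, and let $G_0$ be the connected subgroup
of the adjoint group corresponding to $\g_0$. Put $S=\bbk[\g_1\times\g_1]$.
Let $I\subset S$ be the ideal generated by the coordinates of the bracket
$[x,y]$, and put $R=S/I$. The {\it commuting scheme} of $(\g,\g_0)$ is
$$
\X(\g_1)=\operatorname{Spec}R,
$$
and the associated reduced scheme is the commuting variety $\gt C(\g_1)$.
The earlier results closest to this paper are the following.
\begin{itemize}
\item Yakimova \cite{ya} proved that $\gt C(\g_1)$ is irreducible for
$(\gt{so}_{n+m},\gt{so}_n{\oplus}\gt{so}_m)$. After further work of
Panyushev and Yakimova \cite{py}, the list of pairs with irreducible
$\gt C(\g_1)$ was completed by Bulois \cite{bu}.
\item For pairs of maximal rank, $\X(\g_1)$ is a normal complete
intersection (Panyushev \cite{pa1}). This covers the orthogonal pairs with
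$|n-m|\le1$.
\item For $(\gt h\oplus\gt h,\gt h)$ one gets the commuting scheme of
$\gt h$. Ginzburg \cite{gi} proved that its normalisation is
Cohen--Macaulay. Sempliner and Yang \cite{sy} recently proved that the scheme
itself is normal and Cohen--Macaulay, using the categorical local Langlands
correspondence.
\end{itemize}

We strengthen Yakimova's theorem: for all $n$ and $m$, the commuting scheme of
$(\gt{so}_{n+m},\gt{so}_n{\oplus}\gt{so}_m)$ is normal and Cohen--Macaulay. In
particular, the quadrics $[x,y]=0$ generate a prime ideal. One would like the
same to hold whenever $\gt C(\g_1)$ is irreducible. We decide this for all
pairs outside one series.

In Sections 1--4 we prove that $\X(\g_1)$ is normal and Cohen--Macaulay for all
pairs that are {\it nice} in the sense of Sekiguchi. These include
$(\gt{gl}_{2n},\gt{gl}_n{\oplus}\gt{gl}_n)$ and
$(E_6,\gt{sl}_6{\oplus}\gt{sl}_2)$. They also include
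$(\gt h\oplus\gt h,\gt h)$, so we obtain a short independent proof of the
theorem of \cite{sy} in characteristic zero. Section 5 treats the orthogonal
pairs and $(\gt{sp}_8,\gt{sp}_4{\oplus}\gt{sp}_4)$. In Section 6 we show that
the general statement is false: for $(E_6,F_4)$ the scheme is irreducible but
not reduced. The resulting classification is Theorem~\ref{class}. The pairs
$(\gt{sl}_{2n},\gt{sp}_{2n})$ with $n\ge3$ remain open.

The main idea is that, modulo a large prime, $R$ is locally a direct summand
of the $\D$-module $\D/\D\g_0$ on $\g_1$. The projection onto $R$ is given by
the integral of the restricted enveloping algebra of $\g_0$. For nice pairs
this $\D$-module was studied by Levasseur and Stafford \cite{ls}, and its
adjoint version underlies \cite{gi}. Our use of the splitting imitates the
Frobenius argument showing that strongly $F$-regular rings, introduced in
\cite{hh}, are Cohen--Macaulay. Moment maps of symmetric spaces are also
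studied in the recent preprint \cite{kt} on Killing tensors; we have not been
able to check whether it overlaps with our results.

\section{Commuting scheme}

The centre of $\g$ contributes an affine space as a factor of $\X(\g_1)$, and
ideals of $\g$ lying in $\g_0$ contribute nothing. Every symmetric pair is
defined over $\overline{\mathbb Q}$, and the properties we study are unaffected
by extensions of algebraically closed fields. So we take $\bbk=\mathbb C$.

Let $\gt c\subset\g_1$ be a Cartan subspace, $\Delta$ the restricted root
system, $m_\alpha$ the multiplicity of $\alpha\in\Delta$, and $W$ the Weyl group
of $\Delta$. Set
$$
d=\dim\g_1,\qquad r=\dim\gt c,\qquad c=d-r .
$$
We use the following results of Kostant and Rallis \cite{kr}. For $x\in\g_1$,
the centraliser $(\g_1)_x$ is the orthogonal complement of $[\g_0,x]$. Its
dimension is at least $r$, and $x$ is {\it regular} if it equals $r$. One has
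$\bbk[\g_1]^{G_0}=\bbk[\gt c]^W=\bbk[f_1,\dots,f_r]$ with homogeneous $f_i$. Each
fibre of $\pi=(f_1,\dots,f_r)\colon\g_1\to\bbk^r$ has pure dimension $c$ and
consists of finitely many orbits. The map $\pi$ is smooth at regular elements.
Let $\delta$ be the invariant whose restriction to $\gt c$ is
$\prod_{\alpha>0}\alpha^2$. Then $\delta(x)\neq0$ exactly when $x$ is regular and
semisimple.

The first lemma is essentially known, cf.\ \cite{pa1,po,bu}.

\begin{lm}\label{basic}
The scheme $\X(\g_1)$ has dimension $d+r$, and it is smooth at $(x,y)$ if $x$ or
$y$ is regular. If it is Cohen--Macaulay, then $I$ is prime. If in addition
$\Delta$ is reduced, then $\X(\g_1)$ is normal.
\end{lm}
\begin{proof}
Over the set of regular $x$, the scheme is the kernel of a map of vector bundles
of constant rank, hence a vector bundle of rank $r$. Each fibre of
$(x,y)\mapsto\pi(x)$ is a finite union of conormal bundles of orbits, so it has
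dimension $d$. Thus the locus $\delta(x)=0$ has dimension less than $d+r$. It
follows that $\X(\g_1)$ has a single component of the maximal dimension $d+r$
and is generically smooth along it. A Cohen--Macaulay cone is equidimensional
and has no embedded components, so in that case $I$ is prime.

Suppose $\Delta$ is reduced. By Serre's criterion, it suffices to show that the
commuting pairs of irregular elements form a set of dimension at most $d+r-2$.
Conjugate the semisimple part $t$ of $x$ into $\gt c$. The pairs with $t$ on
two different walls satisfy the bound. If $t$ lies on exactly one wall
$\ker\alpha$, then, by the classification in rank one,
$(\g_1)_t=\ker\alpha\oplus\bbk^{m_\alpha+1}$ and $(\g_0)_t$ acts through
$\gt{so}_{m_\alpha+1}$. All non-zero vectors of $\bbk^{m_\alpha+1}$ are regular,
so $x=t$. The irregular $y$ form a proper closed subset of
$(\g_1)_t\supset\gt c$. Hence these pairs contribute at most $(r-1)+(d-1)$.
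\end{proof}

Since $I$ has height $c$, the ring $R$ is Cohen--Macaulay if and only if
\begin{equation}\label{cm}
\Ext^j_S(R,S)=0\quad\text{for }c<j\le 2d .
\end{equation}

\section{Semisimple and nilpotent elements of nice pairs}

A pair is {\it nice} if $\Delta$ is reduced and $m_\alpha\le2$ for all $\alpha$.
The centraliser $\g_t$ of a semisimple $t\in\g_1$ then also gives a nice pair.
The indecomposable semisimple nice pairs with $\g_1\ne0$ are
$(\gt h\oplus\gt h,\gt h)$, the pairs of maximal rank, and
$$
(\gt{sl}_{2n},\gt{sl}_n{\oplus}\gt{sl}_n{\oplus}\bbk),\qquad
(\gt{so}_{2n+2},\gt{so}_n{\oplus}\gt{so}_{n+2}),\qquad
(E_6,\gt{sl}_6{\oplus}\gt{sl}_2),
$$
see \cite{se,ls}. In each case the centraliser of $\gt c$ in $\g_0$ is toral.
In Sections 2--4 the pair $(\g,\g_0)$ is nice.

Include a nilpotent $e\in\g_1$ in an $\gt{sl}_2$-triple $(e,h,e^-)$ with
$h\in\g_0$ and $e^-\in\g_1$, taking the zero triple if $e=0$. Let $n_j$ be the
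eigenvalues of $\ad h$ on $(\g_1)_e$, with multiplicities, and put
$w(e)=\sum_j(n_j+2)$. Sekiguchi \cite[\S6]{se} proved that $w(e)>d$ if $\g$ is
semisimple, $\g_1\neq0$, and $e$ is $\sigma$-distinguished, that is, $(\g_1)_e$
contains no non-zero semisimple element; see also \cite{ls}. We need this
inequality for all $e$.

\begin{lm}\label{weight}
If $\g_1\ne0$, then $w(e)>d$ for every nilpotent $e\in\g_1$.
\end{lm}
\begin{proof}
We use induction on $\dim\g$. The centre contributes twice as much to $w(e)$ as
to $d$, so let $\g$ be semisimple. By Sekiguchi's result we may assume that $e$
commutes with a semisimple $t\in\g_1$, $t\neq0$. Choose the triple in $\g_t$ and
write $\g=\g_t\oplus\gt m$, where $\gt m=[t,\g]$. The operator $\ad t$ is
invertible on $\gt m$, commutes with the triple, and interchanges $\gt m\cap\g_0$
and $\gt m\cap\g_1$. Hence the contribution of $\gt m\cap\g_1$ to $w(e)$ is half
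the sum of the numbers $\dim V+1$ over the simple $\gt{sl}_2$-summands $V$ of
$\gt m$. This is at least $\dim(\gt m\cap\g_1)$. Now apply the inductive
hypothesis to $\g_t$.
\end{proof}

Put $J=\prod_{\alpha>0}\alpha^{m_\alpha-1}\in\bbk[\gt c]$, and let $\Theta$ be the
invariant restricting to $J^2$. The number $D=\sum_i\deg f_i$ equals
$r+|\Delta|/2$, so
\begin{equation}\label{deg}
D+\deg J=d .
\end{equation}
Let $\Y\subset\g_1\times\g_1$ be the subscheme defined by $f_i(x)=f_i(x')$,
$1\le i\le r$.

\begin{lm}\label{klt}
The scheme $\Y$ is a normal complete intersection, and the pair
$(\Y,\frac12\dv\Theta)$ is Kawamata log terminal (klt).
\end{lm}
\begin{proof}
The fibres of $\Y\to\bbk^r$ have dimension $2c$, so $\Y$ is a complete
intersection. It is smooth where $x$ is regular. Irregular elements occur only
over $\delta=0$ and are nowhere dense in each fibre of $\pi$. Hence $\Y$ is
normal. Being a cone, it is irreducible.

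Let $\Omega$ be the residue form generating the canonical sheaf of $\Y$. The klt
property is equivalent to the local finiteness of the measure
$|\Theta|^{-1}|\Omega\wedge\overline\Omega|$, as one sees on a log resolution.
For a Borel set $B\subset\g_1$, let $v_B$ be the density on $\mathbb C^r$ of the
direct image under $\pi$ of the Lebesgue measure of $B$. Define
$$
\|B\|^2=\int_{\mathbb C^r}v_B^2\,|\Theta|^{-1}.
$$
By Fubini's theorem this is, up to a constant factor, the measure of
$\Y\cap(B\times B)$. By Minkowski's inequality, $\|\cdot\|$ is countably
subadditive. Call $x\in\g_1$ {\it good} if it has a neighbourhood $B$ with
$\|B\|<\infty$. This property is $G_0$-invariant, and it suffices to prove that
every point is good.

Let $\Sigma$ be an affine subspace through $x$ with
$T_x\Sigma+[\g_0,x]=\g_1$. Define $\|\cdot\|_\Sigma$ as above, using
$\pi|_\Sigma$ and the Lebesgue measure of $\Sigma$. For a suitable subspace
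$\gt n\subset\g_0$, the map $\gt n\times\Sigma\to\g_1$,
$(\xi,y)\mapsto\exp(\xi)y$, is biholomorphic near $(0,x)$, and
$\pi(\exp(\xi)y)=\pi(y)$. Therefore $x$ is good if and only if it has a
neighbourhood $B$ in $\Sigma$ with $\|B\|_\Sigma<\infty$.

We argue by induction on $\dim\g$. The centre splits off as a direct factor of
both $\g_1$ and $\mathbb C^r$, so let $\g$ be semisimple and $\g_1\ne0$.

(1) Suppose that $x$ has semisimple part $t\in\gt c\setminus\{0\}$. Take
$\Sigma=(\g_1)_t$. Then $\pi|_\Sigma$ is the quotient map for $\g_t$ followed by
$\gt c/W_t\to\gt c/W$. Near the image of $t$ the latter map is biholomorphic,
and the functions $\Theta$ of $\g$ and of $\g_t$ differ by an invertible factor.
So $x$ is good by induction.

(2) Let $x=e$ be nilpotent. By descending induction on the dimension of the
orbit, we may assume that all nilpotent elements with larger orbits are good.
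Take $\Sigma=e+(\g_1)_{e^-}$. Let $\gamma\colon\mathbb C^*\to G_0$ be the
one-parameter subgroup defined by $h$. The action $s*y=s^2\gamma(s)^{-1}y$
contracts $\Sigma$ to $e$ with weights $n_j+2$. Consequently $\Sigma$ is
transversal to the orbits at all its points and meets $G_0e$ only at $e$. Every
other nilpotent point of $\Sigma$ has $e$ in the boundary of its orbit. Thus all
points of $\Sigma\setminus\{e\}$ are good.

Let $B\subset\Sigma$ be a closed polydisc centred at $e$, in coordinates
diagonalising the action. Let $B'$ be the closure of $B\setminus(\frac12*B)$. It
is compact and avoids $e$, so $\|B'\|_\Sigma<\infty$. We have
$f_i(s*y)=s^{2\deg f_i}f_i(y)$. Thus a real $s>0$ multiplies the measure on
$\Sigma$ by $s^{2w(e)}$, the measure on $\mathbb C^r$ by $s^{4D}$, and $|\Theta|$
by $s^{4\deg J}$. By \eqref{deg},
$$
\|s*B'\|_\Sigma^2=s^{2(2w(e)-4D)+4D-4\deg J}\,\|B'\|_\Sigma^2
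=s^{4(w(e)-d)}\,\|B'\|_\Sigma^2 .
$$
The sets $2^{-k}*B'$, $k\ge0$, cover $B\setminus\{e\}$. By Lemma~\ref{weight},
their norms form a convergent geometric series. Hence $e$ is good.
\end{proof}

We now reduce modulo $p$. The finitely many objects under consideration are
defined over a finitely generated subring $A\subset\mathbb C$. A statement holds
{\it for general reductions} if, after enlarging $A$, it holds after every base
change $A\to\kappa=\overline{\mathbb F}_p$. In particular, $p$ may be assumed odd
and as large as we wish. Reductions are denoted by the same letters. Let
$x_1,\dots,x_d$ be linear coordinates on $\g_1$, and put
$$
L=\kappa[\g_1]/(x_1^p,\dots,x_d^p),\qquad
F=\prod_{i=1}^r\bigl(f_i(x)-f_i(x')\bigr).
$$

\begin{lm}\label{fedder}
Fix $N\ge1$. For general reductions, the image of
$\delta(x)^N\Theta(x)^{(p-1)/2}F^{p-1}$ in $L\otimes L$ is non-zero.
\end{lm}
\begin{proof}
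We may assume $d>0$. By Lemma~\ref{klt}, there is a rational $\varepsilon>0$
such that $(\Y,\Gamma)$ is klt for
$\Gamma=\frac12\dv\Theta+\varepsilon\dv\delta$. Takagi \cite{ta} proved that
general reductions of a klt pair are strongly $F$-regular. For the local ring
$\cO$ of $\Y$ at the origin, this means that for each $b\in\cO\setminus\{0\}$
there are a power $q$ of $p$ and an $\cO$-linear map
$\cO(\lfloor(q-1)\Gamma\rfloor)^{1/q}\to\cO$ sending $b^{1/q}$ to $1$. Take for
$b$ a non-unit, so that $q\ge p$.

Put $g=\delta^N\Theta^{(p-1)/2}$ and $k=(q-1)/(p-1)$. If $\varepsilon(p-1)\ge N$,
then $\dv g^k\le(q-1)\Gamma$. Hence some $\cO$-linear map $\cO^{1/q}\to\cO$ sends
$(bg^k)^{1/q}$ to $1$. By Fedder's lemma \cite{fe}, on a complete intersection
every such map is induced by multiplication by $(F^{q-1})^{1/q}$ followed by a
similar map of the ambient regular local ring. Therefore
$bg^kF^{q-1}=b(gF^{p-1})^k$ is not in the ideal generated by the $q$-th powers of
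the coordinates. Since $k\ge q/p$, the polynomial $gF^{p-1}$ is not in the ideal
generated by their $p$-th powers.
\end{proof}

\section{Differential operators on $\g_1$}

In this section and the next, $\g$ is semisimple and has no non-zero ideal
inside $\g_0$. Let $\D$ be the Weyl algebra generated by the $x_i$ and
$\partial_i$, and let $\tau\colon\g_0\to\D$ be the action by vector fields. Filter
$\D$ by order. The Killing form identifies $\gr\D$ with $S$, and the symbols of
the $\tau(\xi)$ generate $I$. Put
$$
M=\D/\D\tau(\g_0).
$$
Since $\delta$ is invariant, right multiplication by $\delta$ defines an
endomorphism $\rho$ of $M$.

\begin{lm}\label{nilp}
Over $\mathbb C$, there is an $N\ge 1$ such that $\rho^N$ acts as zero on
$\Ext^j_\D(M,\D)$ for $c<j\le2d$.
\end{lm}
\begin{proof}
We have $\gr M=S/I'$ with $I'\supset I$. An operator in $\D\tau(\g_0)$ kills
$\exp(sf)$ for every invariant $f$ and every $s\in\mathbb C$. Taking the leading
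coefficient in $s$, we see that its symbol vanishes at $(x,\dd_xf)$. If
$\delta(x)\ne0$, these differentials fill $(\g_1)_x$. By Lemma~\ref{basic}, over
$\delta\neq0$ the ideals $I$ and $I'$ therefore coincide and define a smooth
subvariety of codimension $c$. So a power of $\delta$ kills $\Ext^j_S(\gr M,S)$
for $j>c$.

Choose a filtered free resolution $P_\bullet\to M$, with terms of finite rank,
such that $\gr P_\bullet$ resolves $\gr M$. Lift $\rho$ to a filtered endomorphism
of $P_\bullet$. Its associated graded map is homotopic to multiplication by
$\delta$. The induced filtration on $E=\Ext^j_\D(M,\D)$ is bounded below, and
$\gr E$ is a subquotient of $\Ext^j_S(\gr M,S)$, compatibly with $\rho$. Hence a
power of $\rho$ strictly lowers the filtration of $E$, and $\rho$ is locally
nilpotent on $E$. Since $E$ is a finitely generated right $\D$-module and $\rho$
is $\D$-linear, $\rho$ is nilpotent on $E$.
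\end{proof}

Now take a general reduction. The restricted enveloping algebra $\mathbf u$ of
$\g_0$ is a finite-dimensional Hopf algebra. By \cite{lsw}, it contains an
element $\Lambda\neq0$ with $\g_0\Lambda=0$, unique up to a scalar. This is the
{\it integral}. The connected reductive group $G_0$ acts on $\kappa\Lambda$ by a
character trivial on the centre, so $\Lambda$ is $G_0$-invariant.

We shall compute the action of $\Lambda$ on $\kappa[\g_1]$ by means of the Cartier
operator $\mathcal C$, see \cite[\S1.3]{bk}. For a nowhere vanishing top form
$\omega$ on a smooth variety, put
$C_\omega(g)=(\mathcal C(g\omega)/\omega)^p$. This is an $\cO^p$-linear map
$\cO\to\cO^p$, and every such map is $g\mapsto C_\omega(bg)$ for a unique function
$b$. The construction is compatible with products and \'etale maps, and
\begin{equation}\label{cartier}
C_\omega(bg)=b^p\,C_{b\omega}(g)\quad\text{for invertible }b .
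\end{equation}
If $\omega=\dd z_1\wedge\dots\wedge\dd z_n$, then the monomials $z^a$ with
$0\le a_i<p$ form a basis of $\cO$ over $\cO^p$, and $C_\omega$ extracts the
coefficient of $(z_1\cdots z_n)^{p-1}$. We write $\bar a=(p-1-a_i)_i$, and
$\dd x$, $\dd f$ for the exterior products of the $\dd x_i$ and of the $\dd f_i$.

\begin{lm}\label{integral}
For general reductions there is a constant $b\neq0$ such that
\begin{equation}\label{formula}
\Lambda g=b\,\Theta^{(p-1)/2}\sum_{0\le a_1,\dots,a_r<p}f^a\,C_{\dd x}(f^{\bar a}g)
\qquad\text{for all }g\in\kappa[\g_1].
\end{equation}
For fixed $N$ and general reductions, $\delta^N\Lambda$ is a non-zero operator
on $L$.
\end{lm}
\begin{proof}
The identity component $T$ of the centraliser of $\gt c$ in $G_0$ is a torus.
The variety $O=G_0/T$ has dimension $c$ and carries an invariant top form
$\eta\neq0$. The operator $\Lambda$ on $\cO_O$ is $\cO_O^p$-linear. Its values are
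killed by $\g_0$, which spans all tangent spaces, so they lie in $\cO_O^p$. Thus
$\Lambda g=C_\eta(bg)$ on $O$. Since $\Lambda$ and $\eta$ are invariant, $b$ is a
constant.

Let us show that $b\ne0$. The Lie algebra $\gt t$ of $T$ has a basis $h_i$ with
$h_i^{[p]}=h_i$. The element $\epsilon=\prod_i(1-h_i^{p-1})$ of $\mathbf u$
satisfies $\epsilon\gt t=0$ and $\epsilon\Lambda=\Lambda$. Hence
$\Lambda\notin\gt t\mathbf u$. Let $\xi_1,\dots,\xi_c$ span a complement of
$\gt t$ in $\g_0$. By the Poincar\'e--Birkhoff--Witt theorem,
$\Lambda\equiv\sum\lambda_a\xi^a$ modulo $\gt t\mathbf u$, where $0\le a_i<p$ and
not all $\lambda_a$ vanish. The vector fields from $\gt t$ vanish at the base
point $o\in O$. Choose local coordinates $z_i$ centred at $o$ and dual there to
the $\xi_i$. If $|a|$ is maximal with $\lambda_a\neq0$, then
$(\Lambda z^a)(o)=a!\,\lambda_a\ne0$. So $b\neq 0$.

Let $\gt c^\circ$ be the complement of the walls in $\gt c$, and let
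$\psi\colon O\times\gt c^\circ\to\g_1$ be the action map. Its Jacobian is a
non-zero multiple of $\prod_{\alpha>0}\alpha^{m_\alpha}$. The Jacobian of
$f_1,\dots,f_r$ on $\gt c$ is a non-zero multiple of $\prod_{\alpha>0}\alpha$. So
$\psi$ is \'etale and, after rescaling $\eta$,
$$
\psi^*\dd x=J\,\eta\wedge\dd f .
$$
These facts hold over $\mathbb C$, hence for general reductions. Every function
$g$ on $\gt c^\circ$ equals $\sum_af^aC_{\dd f}(f^{\bar a}g)$. On
$O\times\gt c^\circ$ the operator $\Lambda$ is $b\,C_\eta\otimes\mathrm{id}$, and
therefore
$$
\Lambda g=b\sum_af^a\,C_{\eta\wedge\dd f}(f^{\bar a}g).
$$
Apply this to $Jg$. Since $\Lambda$ commutes with $J$, formula \eqref{cartier}
gives $J\Lambda g=bJ^p\sum_af^aC_{\dd x}(f^{\bar a}g)$. This is \eqref{formula}.

The pairing $(g,g')\mapsto C_{\dd x}(gg')(0)$ on $L$ is perfect, so it identifies
$\operatorname{End}L$ with $L\otimes L$. By \eqref{formula}, the operator
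$\delta^N\Lambda$ corresponds to
$$
b\,\delta(x)^N\Theta(x)^{(p-1)/2}\sum_af(x)^af(x')^{\bar a}
=b\,\delta(x)^N\Theta(x)^{(p-1)/2}F^{p-1}.
$$
This is non-zero by Lemma~\ref{fedder}.
\end{proof}

\section{$\X(\g_1)$ is normal for nice pairs}

\begin{thm}\label{nice}
The commuting scheme of a nice pair is normal and Cohen--Macaulay.
\end{thm}
\begin{proof}
By Lemma~\ref{basic}, it suffices to prove \eqref{cm}. Fix $N$ as in
Lemma~\ref{nilp}, and let $c<j\le2d$.

(1) Define $\D$ and $M$ over $A$, resolve $M$ by free $\D$-modules of finite rank,
and lift $\rho$ to the resolution. Generic freeness holds for finitely generated
$\D$-modules, because it holds for their associated graded modules. After
localising $A$, we may thus assume that $M$ is $A$-free, and that the cokernels
and cohomology of the dual complex are $A$-free in degrees at most $2d+1$. Then
$\Ext^j_\D(M,\D)$ commutes with base change and embeds into its
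complexification. So $\rho^N$ kills it over $A$, and hence over $\kappa$. In the
same way we may assume that $\Ext_S^j(R,S)$ is $A$-free and commutes with base
change. It is then enough to prove \eqref{cm} for one reduction. Choose one for
which Lemma~\ref{integral} holds, and work over $\kappa$.

(2) The algebra $\D$ is a free module and an Azumaya algebra over its centre
$Z=\kappa[x_i^p,\partial_i^p]$, see \cite[\S\S1--2]{bmr}. The reduced trace
identifies $\Hom_Z(\D,Z)$ with $\D$. Hence
$\Ext^j_Z(M,Z)\cong\Ext^j_\D(M,\D)$ functorially in $M$, and $\rho^N$ kills
$\Ext^j_Z(M,Z)$.

There is a ring isomorphism $S\to Z$ sending a function $g\in\kappa[\g_1]$ to
$g^p$ and the symbol of a vector field $v$ to $v^p-v^{[p]}$ (loc.\ cit.). The
image $I_Z$ of $I$ is generated by the elements $\tau(\xi)^p-\tau(\xi^{[p]})$,
$\xi\in\g_0$. Put $R'=Z/I_Z$ and $\overline\D=\D/I_Z\D$. Then $I_ZM=0$, the algebra
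$\overline\D$ is free over $R'$, and $\tau$ induces a homomorphism
$\mathbf u\to\overline\D$. We must show that $\Ext^j_Z(R',Z)=0$.

(3) The ideal $\gt m=(x_i^p,\partial_i^p)$ of $Z$ kills the $\D$-module $L$. By
Lemma~\ref{integral}, $\delta^N\tau(\Lambda)\notin\gt m\overline\D$. Since
$\overline\D$ is free, there is an $R'$-linear map $\ell\colon\overline\D\to R'$
such that $z=\ell(\delta^N\tau(\Lambda))\notin\gt mR'$. Consider the $Z$-linear
maps
$$
R'\xrightarrow{\ \iota\ }M\xrightarrow{\ \rho^N\ }M\xrightarrow{\ \beta\ }R',
\qquad \iota(1)=1,\quad\beta(P)=\ell(P\,\tau(\Lambda)).
$$
The map $\beta$ is well defined because $\g_0\Lambda=0$. The composition is
multiplication by $z$. Applying $\Ext^j_Z(-,Z)$ and using (2), we find that $z$
kills $\Ext^j_Z(R',Z)$. This module is finitely generated and graded, and $z$ has
a non-zero constant term. So the module is zero.
\end{proof}

\section{$\X(\g_1)$ is normal for $(\gt{so}_{n+m},\gt{so}_n{\oplus}\gt{so}_m)$
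and $(\gt{sp}_8,\gt{sp}_4{\oplus}\gt{sp}_4)$}

For these pairs $\g_0$ is a sum of two ideals, and we impose the two
corresponding groups of equations one after the other. The root system $\Delta$
is reduced in both cases. By Lemma~\ref{basic}, only the Cohen--Macaulay property
needs a proof.

\begin{thm}\label{so}
For all $n$ and $m$, the commuting scheme of
$(\gt{so}_{n+m},\gt{so}_n{\oplus}\gt{so}_m)$ is normal and Cohen--Macaulay.
\end{thm}
\begin{proof}
Let $n\le m$. Identify $\g_1$ with the space of $m\times n$ matrices, so that
$d=mn$ and $r=n$. The ideal $I$ is generated by the entries of the
skew-symmetric matrices $XY^t-YX^t$ and $X^tY-Y^tX$. The entries of the first are
the symplectic products of the $m$ rows of $(X|Y)$, regarded as vectors of
$\bbk^{2n}$. By \cite[Theorem~1.2]{hjps}, the ideal $I_0$ generated by the
pairwise products of generic vectors in a symplectic space is prime, and $S/I_0$
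is Cohen--Macaulay.

At a zero of $I_0$ the rows lie in a Lagrangian subspace, and at a general zero
they span it. Hence $\dim S/I_0=mn+\binom{n+1}2$. The second matrix gives
$\binom n2$ further quadrics. By Lemma~\ref{basic} they cut the dimension down to
$mn+n$, that is, by exactly $\binom n2$. So they form a regular sequence in
$S/I_0$, and $R$ is Cohen--Macaulay.
\end{proof}

In the second case the remaining equations are not a regular sequence. Triality
turns them into determinantal equations, to which the geometric method of Kempf
and Weyman \cite{we} applies.

\begin{thm}\label{sp}
The commuting scheme of $(\gt{sp}_8,\gt{sp}_4{\oplus}\gt{sp}_4)$ is normal and
Cohen--Macaulay.
\end{thm}
\begin{proof}
Here $\g_1=V_b\otimes V_a$ with $V_a$, $V_b$ symplectic of dimension $4$, and
$c=14$. The space $U=V_a\otimes\bbk^2$ is orthogonal of dimension $8$. A
symplectic basis of $V_b$ identifies $\g_1\times\g_1=V_b\otimes U$ with the space
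of quadruples $u_1,\dots,u_4\in U$. Put
$$
\omega=u_1\wedge u_2+u_3\wedge u_4\in\ext^2U=\gt{so}(U).
$$
The ideal $I$ is generated by the scalar products $(u_i,u_j)$ and the coordinates
of $\omega_a$, the orthogonal projection of $\omega$ to $\gt{sp}(V_a)$.

Let $V_\pm$ be the half-spinor modules of $\gt{so}(U)$. Comparing weights, we see
that one of them, say $V_+$, restricts to $\gt{sp}(V_a)\oplus\gt{sl}_2$ as an
orthogonal sum $V_5\oplus V_3$ of subspaces of dimensions $5$ and $3$. Thus
$\gt{so}(U)=\ext^2V_+$ and $\gt{sp}(V_a)=\ext^2V_5$. With $\mathcal S^2_0$ denoting
the traceless symmetric square, we have
$$
\ext^4U=\mathcal S^2_0V_+\oplus\mathcal S^2_0V_-,\qquad
\ext^4V_+=\mathcal S^2_0U\oplus\mathcal S^2_0V_- .
$$
These are the eigenspace decompositions of the Hodge operators. Each of the three
$35$-dimensional modules occurs exactly once in $\mathcal S^2\gt{so}(U)$. Let $I_0$
be generated by the $(u_i,u_j)$ and the coordinates of the
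$\mathcal S^2_0V_-$-component of $u_1\wedge\dots\wedge u_4$.

(1) We claim that $I_0\subset I$. Compute with coefficients in $R$, and let
$\zeta\in\ext^4V_+$ be the exterior square of $\omega\in\ext^2V_+$. The operator
$\omega$ on $U$ has square zero. By multiplicity one, the
$\mathcal S^2_0U$-component of $\zeta$ vanishes, so $*\zeta=\pm\zeta$. On the other
hand, $\omega_a=0$ implies that
$$
\zeta\in(\ext^2V_5\otimes\ext^2V_3)\oplus(V_5\otimes\ext^3V_3).
$$
The Hodge operator maps this subspace onto the complementary subspace
$(\ext^3V_5\otimes V_3)\oplus\ext^4V_5$. Hence $\zeta=0$. By multiplicity one again,
the $\mathcal S^2_0V_-$-component of
$\omega\wedge\omega=2u_1\wedge\dots\wedge u_4\in\ext^4U$ vanishes, as claimed.

(2) The six-dimensional quadric $Q\subset\mathbb P(V_+)$ parametrises one family
of maximal isotropic subspaces of $U$. Let $\mathcal L\subset U\otimes\cO_Q$ and
$\cO(-1)\subset V_+\otimes\cO_Q$ be the tautological bundles, so that
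$\det\mathcal L=\cO(-2)$. Let $\mathcal V$ be the total space of
$V_b\otimes\mathcal L$. It is smooth of dimension $22$ and proper over
$V_b\otimes U$. Its canonical bundle is $\cO(-6+8)=\cO(2)$.

We have $H^0(\mathcal V,\cO)=S/I_0$. Indeed, by the Cauchy formula and the
Borel--Weil theorem, the left-hand side is
$\bigoplus_\lambda\mathcal S_\lambda V_b^*\otimes V(\lambda)$. Here $\lambda$ runs
over the partitions with at most four parts, and $V(\lambda)$ is the simple
$\gt{so}(U)$-module of highest weight $\lambda$. By Weyl's description of
traceless tensors, $S/((u_i,u_j))$ consists of the same summands together with
the summands
$\mathcal S_\lambda V_b^*\otimes V(\lambda_1,\lambda_2,\lambda_3,-\lambda_4)$ for
$\lambda_4>0$. The highest vectors of the first kind are monomials in minors
$D_1,D_2,D_3,D_4^+$ of sizes $1,2,3,4$, and they do not vanish on $\mathcal V$.
Those of the second kind have a minor $D_4^-$ in place of $D_4^+$. This minor is
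a coordinate of the $\mathcal S^2_0V_-$-component of $u_1\wedge\dots\wedge u_4$,
which vanishes on $\mathcal V$. The equality follows.

(3) Let $s\in V_+$ represent a point of $Q$. The nilradical of its stabiliser is
$\ext^2\mathcal L=s\wedge s^\perp$. So locally on $\mathcal V$ we have
$\omega=s\wedge v$ with $v\in s^\perp$, where $(s,v)$ is defined up to the changes
$(s,v)\mapsto(as,a^{-1}v+bs)$. These transition matrices define a vector bundle
$\mathcal F$ with an exact sequence
$$
0\to\cO(-1)\to\mathcal F\to\cO(1)\to0
$$
and a map $\mathcal F\to V_5\otimes\cO$ given by the projections $s_5,v_5$ of
$s,v$. The $2\times2$ minors of this map are the coordinates of
$\omega_a=s_5\wedge v_5$.

Their zero scheme $\mathcal Z\subset\mathcal V$ has codimension at least $4$. To
see this, fix a point of $Q$ and consider
$\omega\colon V_b\otimes\mathcal L\to\ext^2\mathcal L$. This map assigns to four
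vectors of $V_b$ their symplectic products. Its fibre over $0$ has dimension
$11$, and the other fibres have dimension $10$. So the preimage of a subspace of
codimension $k\le5$ has codimension at least $k$. Write $s=s_5+s_3$. If
$s_5\ne0$, the condition $\omega_a=0$ means that $v\in(\bbk s+V_3)\cap s^\perp$.
This has codimension $4$ in $s^\perp$ if $s_3\ne0$, and codimension $3$ if
$s_3=0$. The loci $s_3=0$ and $s_5=0$ have codimensions $3$ and $5$ in $Q$, which
gives the bound.

Consequently $\cO_{\mathcal Z}$ is resolved by the Eagon--Northcott complex
$E_\bullet$, where
$$
E_0=\cO,\qquad E_i=\ext^{i+1}V_5\otimes\mathcal S^{i-1}\mathcal F\quad(1\le i\le4).
$$
For $i\geq1$, the bundles $E_i$ and $E_i^*$ are filtered by line bundles $\cO(j)$
with $|j|\le i-1$.

(4) We have
$H^q(\mathcal V,\cO(j))=\bigoplus_\lambda\mathcal S_\lambda V_b^*\otimes
H^q(Q,\mathcal S_\lambda\mathcal L^*\otimes\cO(j))$. Put
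$\nu=\lambda+\frac j2(1,1,1,1)+(3,2,1,0)$. By Bott's theorem, the $\lambda$-summand
vanishes unless $q$ is the number of pairs $k<l$ with $\nu_k+\nu_l<0$. This number
is $0$ for $j\ge-1$, at most $1$ for $j=-2$, and at most $2$ for $j=-3$.

It follows that $H^q(\mathcal V,E_i)=0$ for $q\ge\max(1,i-1)$. The
hypercohomology spectral sequence now shows that $\cO_{\mathcal Z}$ has no higher
cohomology, and that $H^0(\cO_{\mathcal Z})$ is the cokernel of
$H^0(E_1)\to H^0(E_0)$. By (1) and (2) this cokernel is $R$. Grothendieck duality
for the map from $\mathcal V$ to the $32$-dimensional space $V_b\otimes U$ gives
$$
\Ext^j_S(R,S)\cong\mathbb H^{\,j-10}(\mathcal V,E_\bullet^*\otimes\cO(2)).
$$
The bundles $E_i^*\otimes\cO(2)$ are filtered by line bundles $\cO(k)$ with
$k\ge-1$, so they have no higher cohomology. They sit in degrees $0,\dots,4$.
Hence the right-hand side vanishes for $j>14$, which is \eqref{cm}.
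\end{proof}

\section{A non-reduced commuting scheme and the classification}

\begin{ex}\label{e6}
Let $(\g,\g_0)=(E_6,F_4)$. Then $\g_1$ is the simple $26$-dimensional
$F_4$-module, and it has a non-zero cubic invariant $f$. Consider the covariant
$$
\Phi(x,y)=[\operatorname{grad}f(x),y]\in\g_0 .
$$
It is non-zero, because no non-zero element of $\g_1$ commutes with all of $\g_1$.
The gradient of an invariant maps $\gt c$ to $\gt c$, so $\Phi$ vanishes on
$G_0(\gt c\times\gt c)$. By \cite{pa2}, $\gt C(\g_1)$ is irreducible, and hence is
the closure of this set. Thus the coordinates of $\Phi$ lie in $\sqrt I$. They
span a copy of $\g_0$ in bidegree $(2,1)$.

The part of $I$ of bidegree $(2,1)$ is a quotient of $\g_1\otimes\g_0$. This module
is the sum of three simple modules of dimensions $26$, $273$ and $1053$, see
\cite{sl}. It does not contain the $52$-dimensional module $\g_0$. Therefore
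$I\neq\sqrt I$, and $\X(\g_1)$ is irreducible but not reduced.
\end{ex}

\begin{thm}\label{class}
Suppose that $\g$ is simple and that $(\g,\g_0)$ is not
$(\gt{sl}_{2n},\gt{sp}_{2n})$ with $n\ge3$. The following are equivalent:
\begin{itemize}
\item[\sf(i)] $\X(\g_1)$ is normal;
\item[\sf(ii)] $\X(\g_1)$ is Cohen--Macaulay;
\item[\sf(iii)] the ideal $I$ is prime;
\item[\sf(iv)] $\gt C(\g_1)$ is irreducible and $(\g,\g_0)\ne(E_6,F_4)$;
\item[\sf(v)] the pair has maximal rank or is isomorphic to one of
$(\gt{so}_{n+m},\gt{so}_n{\oplus}\gt{so}_m)$,
$(\gt{sl}_{2n},\gt{sl}_n{\oplus}\gt{sl}_n{\oplus}\bbk)$,
$(\gt{sp}_8,\gt{sp}_4{\oplus}\gt{sp}_4)$,
$(E_6,\gt{sl}_6{\oplus}\gt{sl}_2)$.
\end{itemize}
\end{thm}
\begin{proof}
By Theorems \ref{nice}--\ref{sp}, (v) implies (i) and (ii). Condition (i) implies
(iii) because $\X(\g_1)$ is connected, and (ii) implies (iii) by
Lemma~\ref{basic}. By Example~\ref{e6}, (iii) implies (iv).

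Finally, by \cite[Theorem~4.2.2]{bu}, the variety $\gt C(\g_1)$ is reducible in
the Cartan types AIII ($p\ne q$), CII ($p\neq q$ or $p=q\ge3$),
DIII ($n\neq1,2,4$), EIII, EVI, EVII, EIX and FII. The remaining pairs are those
of types AII and EIV and those in (v). Here we use that
$(\gt{sp}_4,\gt{sp}_2{\oplus}\gt{sp}_2)$ and $(\gt{so}_8,\gt{gl}_4)$ are isomorphic
to $(\gt{so}_5,\gt{so}_4)$ and $(\gt{so}_8,\gt{so}_2{\oplus}\gt{so}_6)$. Since
$(\gt{sl}_4,\gt{sp}_4)\cong(\gt{so}_6,\gt{so}_5)$, condition (iv) implies (v).
\end{proof}

\end{document}
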